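# Density clustering from a logarithmic number of replicates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study density clustering when each object is observed through $m$ independent replicates from its own unknown distribution on $\mathbb R^d$. We show that, once $m$ is of order $\log k$, every region of mass $1/k$ can be located with resolution $\sqrt{\log k/m}$ in time polynomial in $d$, $k$ and $m$. This resolution is optimal and does not depend on $d$. The clusters may have any shape, and the noise only needs a bounded covariance. An affine invariant version removes the covariance bound. In particular, a balanced mixture of $k$ arbitrary Gaussians at Hellinger distance $\Delta$ from one another can be clustered in polynomial time from $O(\Delta^{-2}\log k)$ replicates, and no method succeeds with fewer.

*Keywords:* density clustering, grouped samples, mixture models, moment tensors.

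## 1. Introduction

Clustering often succeeds on data with thousands of coordinates, where density estimation is hopeless. Rinaldo and Wasserman (2010) offered an explanation. They define clusters through a mollified density with a fixed bandwidth. When the data lie on sharply defined or lower-dimensional sets, they obtain rates whose exponent does not involve the dimension.

Their motivating examples, gene profiles and curves, are measured with error. Error in every coordinate moves the data off the lower-dimensional sets, and the mass of a small ball then decays exponentially in $d$. One would like to know whether the clusters can still be found by a feasible computation when the law of the error is unknown.

With one observation per object there is strong evidence that they cannot. For well-separated mixtures of $k$ Gaussians with unknown covariances, statistical query algorithms have complexity $d^{\Omega(k)}$ [Diakonikolas, Kane and Stewart (2017)]. A superpolynomial bound persists when the covariances are bounded and the separation is polylogarithmic in $k$ [Diakonikolas et al. (2023)]. There are also reductions from lattice problems [Bruna et al. (2021)].

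This paper treats the common situation in which each object is measured several times. A simple example shows what is at stake. Suppose there are $k$ true profiles at mutual distance of order one, and each object is seen $m$ times with standard Gaussian noise. If the profiles were known, $m\asymp\log k$ would suffice to classify an object. But the squared distance between two object averages has standard deviation of order $\sqrt d/m$, so comparing distances calls for $m\asymp\sqrt d$. Principal components improve this to $m\asymp\sqrt k$ [Vempala and Wang (2004)]. We prove that $\log k$ replicates suffice in polynomial time, with no knowledge of the noise.

The paper establishes the following.

1. For any distribution of the profiles, and any noise with covariance at most $\sigma^2I$, every ball of mass $1/k$ can be located with resolution $\sigma\sqrt{\log k/m}$ in polynomial time.
2. For log-concave noise, and for finite mixtures under a fourth moment condition, a similar result holds in an affine invariant metric. The covariances may be unequal, ill-conditioned or singular.
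3. The resolution is optimal up to a constant.
4. A graph algorithm applied to the denoised objects recovers clusters of arbitrary shape.

Without separation, a mixture of $k$ arbitrary distributions is identified by $2k-1$ replicates and no fewer [Rabani, Schulman and Swamy (2014), Vandermeulen and Scott (2019)]. With separation, the problem has mostly been studied for mixtures of regressions. Spectral methods use about $\sqrt k$ replicates [Kong et al. (2020a), Jain et al. (2024)]. Sum-of-squares methods use about $k^{1/j}$, in a time whose exponent grows with $j$ [Kong et al. (2020b), Diakonikolas et al. (2025b)], so they need quasi-polynomial time to reach polylogarithmic $m$. We know of no earlier polynomial-time method that works with $k^{o(1)}$ replicates and unknown noise.

The work closest to ours in technique concerns one observation with *known* noise and finitely many profiles. Liu and Li (2022) introduced iterated projections of moment tensors. They clustered spherical Gaussians at separation $\log^{1/2+c}k$, and also translates of a known Poincaré distribution. Diakonikolas and Kane (2024) reached $\sqrt{\log k}$ when all distances are comparable. Do and Dao (2026) obtained polynomial-time density estimation for unrestricted Gaussian location mixtures, and Carpentier and Verzelen (2026) study the sample size that low-degree methods need. We borrow the iterated projections. Our main new tool is a random weight that makes them insensitive to the noise law and to all the mass outside the cluster being sought.

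Section 2 describes the model and Section 3 states the main results. Sections 4 and 5 construct the estimator, and Section 6 extracts the clusters. Examples and open questions follow in Sections 7 and 8. The proofs are collected in Section 9.

**Notation.** We write $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The order $\preceq$ is the positive semidefinite order. Balls $B(y,h)$ are closed. The letter $C$ and subscripted $C_i$, $c_i$ denote positive universal constants, and $C$ may change between appearances. Time is counted in real arithmetic operations, Gaussian draws and eigendecompositions. Throughout, $k\ge2$ is an integer and $t=\lceil\log_2k\rceil$.

## 2. Settings and assumptions

### 2.1. Level set clusters

A *unit* consists of an unobserved random probability measure $F$ on $\mathbb R^d$ and of replicates $X_1,\dots,X_m$ that are i.i.d. from $F$ given $F$. We observe the replicates of $n$ independent units. Each unit has a *profile* $Y=Y(F)$ in a metric space, and $Q$ is the law of $Y$. For $h\ge0$, let
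$$p_h(y)=Q(B(y,h)),\qquad L_h(\lambda)=\{y:p_h(y)\ge\lambda\}.$$
Up to normalization, $p_h$ is the mollified density of Rinaldo and Wasserman (2010) for the spherical kernel. Clusters are connected components of level sets, as in Hartigan (1975). The measure $Q$ need not have a density.

We use two profiles.

- The *location* is the mean of $F$, with the Euclidean distance.
- The *shape* records the mean and the covariance. Put $Z=(1,X)$, $I_0=\operatorname{diag}(0,1,\dots,1)$ and
$$S_\nu(F)=\mathbb E_F\,ZZ^\top+\nu I_0.$$
This is the moment matrix of the mollified measure $F*N(0,\nu I)$. For a fixed $\tau>0$, the shape is $Y=S_{\tau^2}(F)$, and
$$\operatorname{dist}(S,T)=\|\log(S^{-1/2}TS^{-1/2})\|_F.$$

The last expression is a metric on positive definite matrices and is invariant under congruence [Bhatia (2007), Chapter 6]. It is therefore unchanged when both mollified measures undergo the same invertible affine map. The embedding is due to Calvo and Oller (1990).

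### 2.2. Assumptions

We work under one of two conditions. Each defines a noise level $\eta$. The parameters that appear in them are known.

**(C1)** The profile is the location, $\operatorname{Cov}(F)\preceq\sigma^2I$ almost surely, and $m\ge12t$. We set $\eta=\sigma\sqrt{\log k/m}$.

**(C2)** The profile is the shape, and:

- (a) for some $\kappa\ge1$, almost surely, $\operatorname{Var}_F(Z^\top AZ)\le\kappa\operatorname{tr}\{(AS_0(F))^2\}$ for all symmetric $A$;
- (b) $\mathbb E_F|X|^2\le\Lambda^2$ almost surely, where $16\Lambda^2\le2^k\tau^2$;
- (c) either $F$ is almost surely log-concave, or $F$ takes at most $k$ values.

We set $\eta=\sqrt{\kappa\log k/m}$ and require $h+\eta\le c_0$, a small universal constant.

### 2.3. Remarks on the assumptions

Under (C1), nothing is assumed about $Q$. The noise may be heavy-tailed, correlated across coordinates and different for every unit.

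Condition (C2)(a) is an affine invariant bound on fourth moments. Condition (C2)(b) can always be met by increasing $k$, at the cost of a term $\log\log(\Lambda/\tau)$ in $\log k$. Thus $\tau$ may be taken extremely small. Singular measures are allowed.

**Lemma 1.** *Condition (C2)(a) holds with $\kappa=2$ for every Gaussian, and with $\kappa=C\log(d+1)$ for every log-concave measure. If $F$ and $F'$ are Gaussian, the Hellinger distance between $F*N(0,\tau^2I)$ and $F'*N(0,\tau^2I)$ is at most $C\operatorname{dist}(Y(F),Y(F'))$.*

## 3. Rates of convergence

Our estimator consists of a short list $\mathcal L$ of profiles and a rule $\widehat Y$ that maps the replicates of a new unit to an element of $\mathcal L$.

**Theorem 2.** *Assume (C1) or (C2), and put $\rho=C(h+\eta)$. From $n\le(dk)^C$ units, and in time $(dkm)^C$, one can compute a list $\mathcal L$ of size at most $Ck\log k$ and a rule $\widehat Y$ that runs in time $(dkm)^C$. With probability at least $1-1/k$:*

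1. *every point of $L_h(1/k)$ is within $\rho$ of $\mathcal L$;*
2. *for every $F$ satisfying (C1), respectively (C2)(a), with $Y(F)\in L_h(1/k)$,*
$$\mathbb P_F\{\operatorname{dist}(\widehat Y,Y(F))>\rho\}\le1/k.$$

The exponents are universal. The mass outside $L_h(1/k)$ can be close to one and can be placed anywhere.

Let $\widehat Q$ be the empirical law of $\widehat Y$ on $k^4|\mathcal L|$ further units. Define $\widehat p_h$ and $\widehat L_h$ from $\widehat Q$. The next result estimates the level sets at all bandwidths and all levels at once.

**Theorem 3 (Level sets).** *Assume (C1) or (C2), and let $\beta=Q\{p_h<1/k\}+2/k$. With probability at least $1-2/k$, the conclusions of Theorem 2 hold and, for all $h'\ge0$ and all $\lambda$,*
$$L_{h'}(\lambda+\beta)\subseteq\widehat L_{h'+\rho}(\lambda)\subseteq L_{h'+2\rho}(\lambda-\beta).$$
*If $N$ balls of radius $h/2$ cover the support of $Q$, then $\beta\le(N+2)/k$.*

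No procedure, whatever its cost, has a better resolution in general.

**Proposition 4.** *Let $d\ge k\ge16$. Let $F$ be uniform over the $k$ measures $N(\Delta e_j/\sqrt2,\sigma^2I)$, whose means are at distance $\Delta$. If $m\Delta^2\le\sigma^2\log k$, every classifier of a new unit errs with probability at least $1/2$, even if it knows these measures. In particular, this happens if their Hellinger distance $\Delta_H$ is at most $1$ and $m\le\log k/(8\Delta_H^2)$.*

## 4. Locating a dense ball

In this section each unit supplies $12t$ *views* $W_1,\dots,W_{12t}\in\mathbb R^d$, which are i.i.d. given $F$ and have finite conditional second moments. Here $Y$ denotes their conditional mean. In applications, the views are averages over disjoint blocks of $b=\lfloor m/(12t)\rfloor$ replicates.

We look for a point $\mu$ near which $Y$ has mass $1/k$. Given a guess $c$, we find a small subspace of tensors that nearly contains $\mathbb E[(Y-c)^{\otimes t}\mid Y\text{ near }\mu]$. From it we draw a direction that points toward $\mu$ with probability $k^{-C}$. We then let the data prune the resulting guesses, and repeat.

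### 4.1. Preliminaries

For a center $c$, put
$$G=I+\tfrac15\sum_{l=1}^5(W_l-c)(W_l-c)^\top,\qquad \bar G=\mathbb E[G\mid F].$$
We use the following condition, in which $a\ge2$ is a universal constant.

**(R)** Almost surely, for every $c$ and every nonzero $B\succeq0$,
$$\mathbb E[1/\operatorname{tr}(BG)\mid F]\le a/\operatorname{tr}(B\bar G).$$

**Lemma 5.** *Condition (R) holds if $\operatorname{Cov}(W_1\mid F)\preceq I$. It also holds if, given $F$, $W_1$ is the image of a log-concave vector under a polynomial map of degree at most two.*

Tensors of order $t$ are too large to store. We call a subspace $V\subseteq(\mathbb R^d)^{\otimes s}$ *nested* if an orthonormal basis of it is given by the rows of $\Phi_s$, where
$$\Phi_0=1,\qquad \Phi_j=B_j(\Phi_{j-1}\otimes I),$$
and each $B_j$ is a stored matrix of polynomial size with orthonormal rows. Then $\Phi_s(x_1\otimes\dots\otimes x_s)$ and $\Phi_s(G_1\otimes\dots\otimes G_s)\Phi_s^\top$ can be computed recursively in polynomial time.

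### 4.2. The moment subspace

We translate so that $c=0$.

**Lemma 6.** *Assume (R) and let $K\ge2$ be an integer. With a number of units and a time polynomial in $d$, $K$ and $t$, one can compute a nested $V\subseteq(\mathbb R^d)^{\otimes t}$ with $\dim V\le K$ and the following property. With probability at least $1/2$, for every $\varphi=\varphi(F)$ for which the right side is finite,*
$$\operatorname{dist}\big(\mathbb E[\varphi Y^{\otimes t}],V\big)^2\le28\,a^tK^{-1/2}\,\mathbb E\big[\varphi^2\|\bar G\|^t\big].$$

The right side involves only the units on which $\varphi\ne0$. To achieve this, we weight each unit by the reciprocal of a statistic computed from separate views. In a space of dimension $D$, the weight bounds the trace of a cross-moment matrix, while it costs the units of interest a factor of order $\sqrt D$. The lower half of the spectrum is of order $1/D$, so it can be discarded. A square-root gain in dimension was also exploited by Diakonikolas et al. (2025a), for first moments under Gaussian noise. Cross-moments between views go back at least to Anandkumar, Hsu and Kakade (2012).

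For finite mixtures, truncation can replace the weight, and (R) is not needed.

**Lemma 7.** *Suppose that $F$ takes at most $k$ values. Let $R>0$ be given, and let $F_0$ be a value with probability at least $k^{-2}$, view mean $y$, and $\mathbb E_{F_0}W_1W_1^\top\preceq2R^2I$. With a number of units and a time polynomial in $d$ and $k$, one can compute a nested $V$ with $\dim V\le k$ such that $\operatorname{dist}(y^{\otimes t},V)\le(R/8)^t$ with probability at least $1/2$.*

### 4.3. Moving and pruning

Given a nested $V\subseteq(\mathbb R^d)^{\otimes t}$, draw a standard Gaussian element of $V$ and a uniform index $j\le t$. Contract every mode except the $j$th with an independent standard Gaussian vector, and normalize the result to a unit vector $v$. Gaussian contractions of this kind were used by Barak, Kelner and Steurer (2015).

**Lemma 8.** *For each $K_0\ge2$ there are $\alpha,c_1\in(0,1)$, depending only on $K_0$, with the following property. Suppose that $\dim V\le K_0^t$, that $|u|=1$, and that the projection of $u^{\otimes t}$ onto $V$ has norm at least $4^{-t}$. Then $\mathbb P(\langle v,u\rangle\ge\alpha)\ge c_1^t$.*

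A unit *selects* a point from a finite list $\mathcal L$ by a median tournament, as in Lugosi and Mendelson (2019). For $c\ne c'$ in $\mathcal L$, let
$$\widehat s(c,c')=\operatorname*{median}_l\Big\langle W_l-\frac{c+c'}2,\ \frac{c'-c}{|c'-c|}\Big\rangle,\qquad\widehat s(c,c)=0.$$
The selected point $\widehat c$ minimizes $\max_{c'}\widehat s(c,c')$.

**Lemma 9.** *Suppose that $\operatorname{Cov}(W_1\mid F)\preceq I$ and $z\ge1$. Given $F$, we have $|\widehat c-Y|\le\operatorname{dist}(Y,\mathcal L)+4z$ with probability at least $1-|\mathcal L|^2(2/z)^{12t}$.*

Fix $K_0=\lceil(1792a)^2\rceil$, take $\alpha$ and $c_1$ from Lemma 8, and put $\gamma=\alpha^2/16$. The procedure is shown in Table 1, where $C_0$ is a large universal constant.

**Table 1.** *Locating the dense balls of radius $r$.*

1. Let $R_j=C_0(r+1)(1-\gamma)^{-j}$ and $\ell_j=j+8t+2$. Let $j_*\ge0$ be the first index with $R_{j_*}\ge r+2\sqrt d$. Form $\mathcal L_{j_*}$ from one view of each of $2k\ell_{j_*}$ units.
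2. For $j=j_*,\dots,1$:
   - (a) For each $c\in\mathcal L_j$, repeat the following $\lceil2\ell_jc_1^{-t}\rceil$ times with fresh units. Center the views at $c$. Compute $V$ by Lemma 6 with $K=K_0^t$, or by Lemma 7 with $R=R_j$. Draw $v$ and propose $c+\alpha R_jv/2$. Let $\mathcal L_j^+$ consist of $\mathcal L_j$ and all the proposals.
   - (b) Let $2k\ell_{j-1}$ fresh units each select a point of $\mathcal L_j^+$. These points form $\mathcal L_{j-1}$.
3. Return $\mathcal L_0$.

**Proposition 10.** *Suppose that (R) holds or that $F$ takes at most $k$ values. Let $\mu$ be a point such that the event*
$$\mathcal T=\{|Y-\mu|\le r,\ \operatorname{Cov}(W_1\mid F)\preceq I\}$$
*has probability at least $1/k$. The procedure in Table 1 uses at most $(dk)^C$ units and operations, and $|\mathcal L_0|\le Ck\log k$. With probability at least $1-k^{-8}$, $\operatorname{dist}(\mu,\mathcal L_0)\le C_0(r+1)$.*

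## 5. Lowering the bandwidth

For shapes there is no common scale on which the noise is bounded. We create one by mollifying heavily, and then halve the mollifying variance repeatedly. The estimate from one step whitens the data for the next. Kamath et al. (2019) use such recursive preconditioning for a single Gaussian. Here a whole list must be carried along and pruned.

For positive definite $S$, write $\|A\|_S=\|S^{-1/2}AS^{-1/2}\|_F$. At variance $\nu$, the views $W_l$ are the block averages of $ZZ^\top+\nu I_0$, so their mean is $S_\nu(F)$.

Selection now uses tests, following Birgé (2006). For each unordered pair $T\ne T'$ in a list of positive definite matrices, let
$$D(T,T')=\|T-T'\|_{T+T'},\qquad A=\frac{(T+T')^{-1}(T-T')(T+T')^{-1}}{D(T,T')}.$$
We say that $T'$ *beats* $T$ if the median of the numbers $\operatorname{tr}(AW_l)$ is at least as close to $\operatorname{tr}(AT')$ as to $\operatorname{tr}(AT)$, and likewise with the roles exchanged. The score of $T$ is the largest $D(T,T')$ over the $T'$ that beat it, or zero if there are none. The unit selects a matrix $\widehat T$ of minimal score.

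**Lemma 11.** *Let $F$ satisfy (C2)(a), put $S=S_\nu(F)$, and suppose that $\|T_*-S\|_S\le\varepsilon$ for some $T_*\in\mathcal L$. Let $z\ge1$ and assume that $\varepsilon'=4\varepsilon+4z\sqrt{\kappa/b}\le1/4$. Then $\|\widehat T-S\|_S\le7\varepsilon'$ with probability at least $1-|\mathcal L|(2/z)^{12t}$.*

**Table 2.** *Lowering the mollifying variance.*

1. Let $\nu_j=2^j\tau^2$ and $\mathcal M_k=\{\operatorname{diag}(1,\nu_kI)\}$.
2. For $j=k,\dots,1$, form the views at variance $\nu_{j-1}$.
   - (a) For each $H\in\mathcal M_j$, run Table 1 in the Euclidean space of symmetric matrices. Use fresh units, the views $\sqrt{b/(16\kappa)}\,H^{-1/2}W_lH^{-1/2}$, and $r=8h\sqrt{b/(16\kappa)}$. Undo the linear map and pool the positive definite outputs. If there are none, stop.
   - (b) Let $\lceil16k\log k\rceil$ fresh units each select a matrix from the pool. These matrices form $\mathcal M_{j-1}$.
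3. Return $\mathcal M_0$.

## 6. Approximating the clusters

Once the units are denoised, clusters can be read from a graph, as in Ester et al. (1996), Chaudhuri and Dasgupta (2010) and Rinaldo and Wasserman (2010). Call $c\in\mathcal L$ a *core point* if $\widehat p_{3\rho}(c)\ge\lambda/2$. Join two core points when their distance is at most $5\rho$. Label a new unit by the connected component that contains $\widehat Y$, if there is one.

**Theorem 12.** *Assume (C1) or (C2). Suppose that the support of $Q$ is a union of compact connected sets $\mathcal S_1,\dots,\mathcal S_J$ at mutual distance greater than $13\rho$. Suppose also that $p_h\ge\lambda\ge8/k$ on the support. With probability at least $1-2/k$, the graph has exactly $J$ components, which can be numbered so that a new unit is mislabeled with probability at most $1/k$.*

The number $J$ need not be known. The sets $\mathcal S_j$ need not be smooth, linearly separable or of the same dimension.

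## 7. Examples

### 7.1. Mixtures with arbitrary covariances

**Corollary 13.** *Let $F$ take finitely many values, each with probability at least $w$, and each satisfying (C2)(a) and $\mathbb E_F|X|^2\le\Lambda^2$. Suppose that their shapes are at mutual distance at least $\Delta$. Given $\varepsilon>0$, put*
$$k=\lceil\max\{8/w,\ 1/\varepsilon,\ 2\log_2(4\Lambda/\tau)\}\rceil.$$
*If $m\ge C\kappa\log k/\min(1,\Delta)^2$, then in time $(dkm)^C$, with probability at least $1-2/k$, one finds the number of components and a classifier with error at most $\varepsilon$. For Gaussian components, $\kappa=2$ and $\Delta$ may be the least Hellinger distance between the mollified components.*

The components may have the same mean, or lie on different affine subspaces. Gaussian mixtures of this generality are the ones for which the lower bounds quoted in Section 1 hold when $m=1$. By Proposition 4, the number of replicates is optimal up to a constant.

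### 7.2. Lower-dimensional clusters in noise

Suppose that the locations lie on compact connected sets and that $Q(B(y,\sigma))\ge\lambda$ on these sets. For an $s$-dimensional manifold, $\lambda$ is typically of order $\sigma^s$. Take $h=\sigma$ and $k\ge8/\lambda$. By Theorem 12, a separation $C\sigma$ and $O(\log k)$ replicates suffice under (C1). The noise vector itself may have length $\sigma\sqrt d$, far more than the separation.

### 7.3. Counts

Replicates can sometimes be made from a single observation [Neufeld et al. (2024)]. Suppose that, given $Y$, the coordinates of $X$ are independent Poisson variables with means $Y_i\le\sigma^2$. Assign each counted event at random to one of $m=12t$ parts, and multiply each part by $m$. The parts are i.i.d. given $Y$, with mean $Y$ and covariance at most $m\sigma^2I$. Theorems 2, 3 and 12 then hold for a single count vector per unit, with $\eta=\sigma\sqrt{\log k}$.

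## 8. Discussion

With logarithmically many replicates, density clustering under unknown noise has no gap between statistical and polynomial-time resolution, apart from constants. The exponent produced by our proof is extremely large, mainly because of Lemma 8. The results therefore establish what is possible in polynomial time, and they do not yet give a practical method.

Two questions remain. First, our shapes see only two moments of $F$, or of a chosen feature vector. We do not know whether arbitrary distributions on a finite set, separated in Hellinger distance, can be clustered in polynomial time from $O(\log k)$ replicates. Condition (C2)(a) fails for them because of rare symbols. Second, when the noise has light tails and the separation is polylogarithmic, a bounded number of replicates might suffice.

## 9. Proofs

We use three facts about the norms $\|\cdot\|_S$. The first follows from $\|A\|_S^2=\operatorname{tr}(AS^{-1}AS^{-1})$. The others follow by diagonalizing $S^{-1/2}TS^{-1/2}$.

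- (N1) If $S\preceq xT$, then $\|A\|_T\le x\|A\|_S$.
- (N2) If $\|T-S\|_S\le1/2$, then $S/2\preceq T\preceq2S$ and $\operatorname{dist}(S,T)\le2\|T-S\|_S$.
- (N3) If $\operatorname{dist}(S,T)\le1$, then $\|T-S\|_S\le2\operatorname{dist}(S,T)$.

We also use a bound on medians. Consider $12t$ i.i.d. variables with variance at most $s^2$. If their median is farther than $zs$ from their mean, so are at least $6t$ of them. By Chebyshev's inequality and a union bound over subsets,
$$\mathbb P(|\text{median}-\text{mean}|>zs)\le(2/z)^{12t}.\tag{1}$$

The proofs of Theorems 2 and 3 follow those of the lemmas on which they rely.

**Proof of Lemma 1.** Write $Z=T(1,X_0)$, where $X_0$ is isotropic with the dimension of the affine hull of the support. Then $S_0(F)=TT^\top$ and $\operatorname{tr}\{(AS_0(F))^2\}=\|T^\top AT\|_F^2$. Hence we may assume that $X$ is isotropic.

In that case $Z^\top AZ=a_0+2u^\top X+X^\top BX$, with $\|A\|_F^2\ge2|u|^2+\|B\|_F^2$. For a Gaussian the variance is $4|u|^2+2\|B\|_F^2$. For an isotropic log-concave measure, Klartag (2023) proves that $\operatorname{Var}f\le C\log(d+1)\,\mathbb E|\nabla f|^2$ for smooth $f$. Here $\mathbb E|\nabla f|^2=4|u|^2+4\|B\|_F^2$.

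For the last claim, affine invariance lets us take the mollified measures to be $N(0,I)$ and $N(\mu,\Sigma)$. Let $x$ be the distance between the shapes. We may assume that $x\le1/8$, since the Hellinger distance is bounded. By (N3), $|\mu|\le2x$ and $\|\Sigma-I\|_F\le3x$. The squared Hellinger distance is at most the Kullback–Leibler divergence $\{|\mu|^2+\operatorname{tr}(\Sigma-I)-\log\det\Sigma\}/2$, which is at most $Cx^2$. ∎

**Proof of Proposition 4.** Comparison with $N(0,\sigma^2I)^{\otimes m}$ shows that the mutual information between the label and the replicates is at most $m\Delta^2/(4\sigma^2)\le(\log k)/4$. By Fano's inequality, the error is at least $1-1/4-\log2/\log k\ge1/2$. Finally, $\Delta_H^2=2(1-e^{-\Delta^2/(8\sigma^2)})$, so $\Delta_H\le1$ implies $\Delta^2\le8\sigma^2\Delta_H^2$. ∎

**Proof of Lemma 5.** Condition on $F$, take $c=0$, and put $q(x)=\operatorname{tr}B+x^\top Bx$. Then $\operatorname{tr}(BG)$ is the average of five independent copies of $q(W)$, and $\operatorname{tr}(B\bar G)=\mathbb Eq$.

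In the first case, let $\xi=W-Y$. We have
$$\mathbb Eq\le2\operatorname{tr}B+Y^\top BY\le2q(W)+2\xi^\top B\xi.$$
Since $q\ge\operatorname{tr}B$ and $\mathbb E\,\xi^\top B\xi\le\operatorname{tr}B$, this gives $\mathbb E[\mathbb Eq/q(W)]\le4$. As $\operatorname{tr}(BG)\ge q(W_1)/5$, any $a\ge20$ works.

In the second case, $q(W)$ is a nonnegative polynomial of degree at most four in a log-concave vector. Theorem 8 of Carbery and Wright (2001) gives $\mathbb P(q\le x\,\mathbb Eq)\le Cx^{1/4}$ for all $x>0$, with $C$ independent of the dimension. If the average of five copies is at most $x\,\mathbb Eq$, each copy is at most $5x\,\mathbb Eq$. This has probability at most $Cx^{5/4}$. Integrating the tail gives (R). ∎

**Proof of Lemma 6.** Put $\widetilde Y=Y/\|\bar G\|^{1/2}$. Since $YY^\top\preceq\bar G$, we have $|\widetilde Y|\le1$.

*Step 1: halving a subspace.* Let $U\subseteq(\mathbb R^d)^{\otimes s}$, $s\le t$, be nested, with dimension $D\ge2$ and basis matrix $\Phi$. We construct $U'\subseteq U$ of dimension $\lceil D/2\rceil$ such that, with probability at least $1-\varepsilon$,
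$$\mathbb E\langle x,\widetilde Y^{\otimes s}\rangle^2\le4a^sD^{-1/2}\quad\text{for all unit vectors }x\in U\text{ orthogonal to }U'.\tag{2}$$

Use $10s$ views of a unit to form conditionally independent copies $G_1,\dots,G_s,G_1',\dots,G_s'$ of $G$. Put
$$\Gamma=\Phi(G_1\otimes\dots\otimes G_s)\Phi^\top,\qquad\bar\Gamma=\Phi\bar G^{\otimes s}\Phi^\top,$$
and define $\Gamma'$ from the $G_j'$. Let $q=\operatorname{tr}(\Gamma\Gamma')$ and $w=q^{-1/2}$. Note that $\Gamma,\Gamma'\succeq I$, so $q>0$.

Fix all but one of the $2s$ factors at positive definite values. As a function of the remaining factor, $q$ is linear and is nonnegative on positive semidefinite matrices. It therefore has the form $\operatorname{tr}(B\,\cdot)$ with $B\succeq0$ and $B\ne0$. Applying (R) to one factor at a time gives
$$\mathbb E[w^2\mid F]\le a^{2s}/\|\bar\Gamma\|_F^2.\tag{3}$$
Also $\mathbb E[q\mid F]=\|\bar\Gamma\|_F^2\le D\|\bar G\|^{2s}$. By Jensen's inequality, $\omega=\mathbb E[w\mid F]$ satisfies
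$$D^{-1/2}\|\bar G\|^{-s}\le\omega\le a^s/\|\bar\Gamma\|_F.\tag{4}$$

Use $2s$ further views to form two conditionally independent copies $\psi,\psi'$ of $\Phi(W_1\otimes\dots\otimes W_s)$. Their conditional mean is $y_U=\Phi Y^{\otimes s}$, and
$$y_Uy_U^\top\preceq\mathbb E[\psi\psi^\top\mid F]\preceq\bar\Gamma.$$
Define
$$M=\mathbb E[w\psi\psi'^\top]=\mathbb E[\omega\,y_Uy_U^\top]\succeq0.$$
Since $|y_U|^2\le\|\bar\Gamma\|_F$, the upper bound in (4) gives $\operatorname{tr}M\le a^s$. By (3) and conditional independence,
$$\mathbb E\|w\psi\psi'^\top\|_F^2\le a^{2s}\,\mathbb E\big[(\operatorname{tr}\bar\Gamma)^2/\|\bar\Gamma\|_F^2\big]\le a^{2s}D.$$

Let $\widehat M$ be the symmetrized average of $w\psi\psi'^\top$ over $\lceil D^3/\varepsilon\rceil$ units. By Chebyshev's inequality, $\|\widehat M-M\|\le a^s/D$ with probability at least $1-\varepsilon$. Let $U'$ be spanned by the top $\lceil D/2\rceil$ eigenvectors of $\widehat M$, where $U$ is identified with $\mathbb R^D$ through $\Phi$.

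The eigenvalue of $M$ of index $\lceil D/2\rceil+1$ is at most $2a^s/D$. By Weyl's inequality, every unit vector $x\in U$ orthogonal to $U'$ has $x^\top Mx\le4a^s/D$. The lower bound in (4) gives $\mathbb E\langle x,\widetilde Y^{\otimes s}\rangle^2\le D^{1/2}x^\top Mx$. This proves (2).

*Step 2: the chain.* Let $V_0=\mathbb R$. To obtain $V_s$, start from $V_{s-1}\otimes\mathbb R^d$ and halve it, with fresh units, until its dimension is at most $K$. All these subspaces are nested and have dimension at most $Kd$. There are at most $t\lceil\log_2d\rceil$ halvings in total. With $\varepsilon=1/\{2t(1+\log_2d)\}$, all of them succeed with probability at least $1/2$. We work on this event and set $V=V_t$.

Fix $s$. A halving at least halves $D-1$, and it is performed only when $D-1\ge K$. So a halving that is followed by $j$ others has $D\ge2^jK$.

Let $P_s$ be the projection onto the orthogonal complement of $V_s$ in $V_{s-1}\otimes\mathbb R^d$. Split a unit vector $x$ in its range into the orthogonal pieces removed by the successive halvings. By (2) and the Minkowski and Cauchy–Schwarz inequalities,
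$$\mathbb E\langle x,\widetilde Y^{\otimes s}\rangle^2\le\sum_{j\ge0}4a^s(2^jK)^{-1/2}\le14a^sK^{-1/2}.\tag{5}$$

The projection onto $V_t^\perp$ is the sum of the mutually orthogonal projections $P_s\otimes I^{\otimes(t-s)}$, $1\le s\le t$. Let $\phi=\varphi\|\bar G\|^{t/2}$, so that $\varphi Y^{\otimes t}=\phi\widetilde Y^{\otimes t}$. Let $\zeta_i$ run over the coordinates of $\phi\widetilde Y^{\otimes(t-s)}$. By (5) and the Cauchy–Schwarz inequality,
$$\big|(P_s\otimes I^{\otimes(t-s)})\,\mathbb E[\phi\widetilde Y^{\otimes t}]\big|^2=\sum_i\big|\mathbb E[\zeta_iP_s\widetilde Y^{\otimes s}]\big|^2\le14a^sK^{-1/2}\sum_i\mathbb E\zeta_i^2.$$
The last sum is at most $\mathbb E\phi^2$, because $|\widetilde Y|\le1$. Summing over $s$ and using $a\ge2$ completes the proof. ∎

**Proof of Lemma 7.** Rescale so that $2R^2=1$. Then $|y|\le1$. Put $\varepsilon=12^{-t}/(2t)$ and $V_0=\mathbb R$.

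Given $V_{s-1}$, let $U=V_{s-1}\otimes\mathbb R^d$, with dimension $D\le kd$. If $D\le k$, take $V_s=U$. Otherwise form $\psi$ and $\psi'$ as in the previous proof, and replace each by zero when its norm exceeds $D/\varepsilon$. Under $F_0$, the untruncated vector has $\mathbb E|\psi|^2\le D$. So the truncated mean $\bar y$ under $F_0$ is within $\varepsilon$ of $\Phi y^{\otimes s}$.

For the truncated vectors, $M=\mathbb E\psi\psi'^\top$ is positive semidefinite, has rank at most $k$, and dominates $k^{-2}\bar y\bar y^\top$. Since these vectors are bounded, polynomially many units give a symmetric estimate with $\|\widehat M-M\|\le\varepsilon^2/(2k^2)$, with probability at least $1-1/(2t)$.

Let $V_s$ be spanned by the top $k$ eigenvectors of $\widehat M$. Every unit vector $x\in U$ orthogonal to $V_s$ has $x^\top Mx\le\varepsilon^2/k^2$. Hence $\bar y$ is within $\varepsilon$ of $V_s$, and
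$$\operatorname{dist}(y^{\otimes s},V_s)\le\operatorname{dist}(y^{\otimes(s-1)},V_{s-1})+2\varepsilon.$$
After $t$ steps the distance is at most $12^{-t}\le(R/8)^t$. ∎

**Proof of Lemma 8.** Let $v_j$ be the unnormalized vector obtained when mode $j$ is left free. Its coordinates can be computed by applying $\Phi_t$ to $d$ product tensors.

Choose coordinates in which $u=e_1$. For a multi-index $i\in\{1,\dots,d\}^t$, let $\pi_i$ be the corresponding diagonal entry of the projection onto $V$, and let $n(i)$ be the number of entries of $i$ equal to $1$. Then $\sum_i\pi_i\le K_0^t$ and $\pi_{(1,\dots,1)}\ge16^{-t}$.

Put $\theta=(32K_0)^2$. Let $\mathbb P'$ be the law under which the contracting vectors have mean $\sqrt{\theta-1}\,u$ rather than zero. Their second moment matrix is then $\operatorname{diag}(\theta,1,\dots,1)$. With $\Sigma=\sum_i\pi_i\theta^{n(i)}$, we obtain
$$\mathbb E'|v_j|^2\le\Sigma,\qquad\sum_{j=1}^t\mathbb E'\langle v_j,u\rangle^2=\theta^{-1}\sum_in(i)\,\pi_i\,\theta^{n(i)}.$$
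The indices with $n(i)\le t/2$ contribute at most $K_0^t\theta^{t/2}\le16^{-t}\theta^t/2\le\Sigma/2$ to $\Sigma$. Hence some $j$ satisfies $\mathbb E'\langle v_j,u\rangle^2\ge\Sigma/(4\theta)$.

For this $j$, let $E$ be the event $\langle v_j,u\rangle^2>|v_j|^2/(8\theta)$. Gaussian hypercontractivity states that $\mathbb Ef^4\le9^t(\mathbb Ef^2)^2$ for every polynomial $f$ of degree at most $t$ in Gaussian variables [Janson (1997), Theorem 5.10]. Therefore
$$\frac{\Sigma}{8\theta}\le\mathbb E'\Big[\langle v_j,u\rangle^2-\frac{|v_j|^2}{8\theta}\Big]\le\mathbb E'\big[\langle v_j,u\rangle^21_E\big]\le3^t\,\Sigma\,\mathbb P'(E)^{1/2}.$$

The likelihood ratio $d\mathbb P'/d\mathbb P$ has second moment at most $e^{\theta t}$. By the Cauchy–Schwarz inequality,
$$\mathbb P(E)\ge e^{-\theta t}\mathbb P'(E)^2\ge(8\theta)^{-4}(81e^\theta)^{-t}.$$
The index $j$ is drawn with probability $1/t$, and $v_j$ has a symmetric distribution. The claim follows with $\alpha=(8\theta)^{-1/2}$. ∎

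**Proof of Lemma 9.** Let $s(c,c')$ be the quantity defining $\widehat s(c,c')$ with $Y$ in place of $W_l$. By (1), $|\widehat s-s|\le z$ for all pairs, with the stated probability. Note that
$$|Y-c|^2-|Y-c'|^2=2|c-c'|\,s(c,c').$$
If $c_*$ is a point of $\mathcal L$ nearest to $Y$, then $s(c_*,c')\le0$ for all $c'$. Thus $\widehat s(\widehat c,c_*)\le\max_{c'}\widehat s(c_*,c')\le z$, and so $s(\widehat c,c_*)\le2z$. Since $|\widehat c-c_*|\le|Y-\widehat c|+|Y-c_*|$, the displayed identity gives $|Y-\widehat c|-|Y-c_*|\le4z$. ∎

**Proof of Proposition 10.** Take $C_0\ge8$.

*Step 1: one proposal.* Let $R=R_j$ and suppose that $r_0=|\mu-c|\in[R/2,R]$. Translate so that $c=0$, and put $u=\mu/r_0$. Since $r_0\ge4(r+1)$, on $\mathcal T$ we have
$$\langle Y,u\rangle\ge3r_0/4,\qquad|Y|\le5r_0/4,\qquad\|\bar G\|\le2+|Y|^2\le2r_0^2.$$

Under (R), let $\Theta=\mathbb E[Y^{\otimes t}\mid\mathcal T]$. Apply Lemma 6 with $\varphi=1_{\mathcal T}/\mathbb P(\mathcal T)$, and use $k\le2^t$. With probability at least $1/2$,
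$$\operatorname{dist}(\Theta,V)^2\le28(4a)^tK_0^{-t/2}r_0^{2t}\le(r_0/4)^{2t}.$$
In the finite case, some value of $F$ in $\mathcal T$ has probability at least $k^{-2}$. Let $y$ be its view mean and put $\Theta=y^{\otimes t}$. Lemma 7 gives the same bound, because $R/8\le r_0/4$.

In both cases $\langle\Theta,u^{\otimes t}\rangle\ge(3r_0/4)^t$ and $|\Theta|\le(5r_0/4)^t$. The projection of $u^{\otimes t}$ onto $V$ therefore has norm at least
$$\frac{(3/4)^t-(1/4)^t}{(5/4)^t}\ge4^{-t}.$$
By Lemma 8, $\langle v,u\rangle\ge\alpha$ with overall probability at least $c_1^t/2$. On this event,
$$|\alpha Rv/2-\mu|^2\le r_0^2-\alpha^2Rr_0+\alpha^2R^2/4\le(1-\alpha^2/4)R^2\le(1-2\gamma)^2R^2.$$

*Step 2: induction.* We show that $\operatorname{dist}(\mu,\mathcal L_j)\le R_j$ for all $j$. On $\mathcal T$, a view is within $2\sqrt d$ of $Y$ with probability at least $3/4$. So the claim fails for $j_*$ with probability at most $e^{-\ell_{j_*}}$.

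Suppose that it holds for some $j\ge1$. Either $\mathcal L_j$ already contains a point within $R_j/2$ of $\mu$, or Step 1 applies. In both cases $\operatorname{dist}(\mu,\mathcal L_j^+)\le(1-2\gamma)R_j$, except with probability $e^{-\ell_j}$.

We have $|\mathcal L_j^+|\le C^t(j+1)^2$, with $C$ independent of $C_0$. Put $z_j=C_1(j+1)$, with $C_1$ so large that $|\mathcal L_j^+|^2(2/z_j)^{12t}\le1/2$. By Lemma 9, with probability at least $1/(2k)$ a fresh unit lies in $\mathcal T$ and selects a point within
$$(1-2\gamma)R_j+2r+4z_j$$
of $\mu$. Since $(1-\gamma)^{-j}\ge\gamma(j+1)$, a large enough $C_0$ ensures that $2r+4z_j\le\gamma R_j$ for all $j$. The selected point is then within $R_{j-1}$ of $\mu$. All $2k\ell_{j-1}$ units fail with probability at most $e^{-\ell_{j-1}}$.

The total failure probability is at most $2\sum_{j\ge0}e^{-\ell_j}\le k^{-8}$. Finally, $j_*\le C\log(2d)$, and every step has cost polynomial in $d$ and $k$. ∎

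**Proof of Lemma 11.** Fix $T'\ne T_*$ in $\mathcal L$. Put $H=T_*+T'$ and let $A$ be the matrix of this pair. Then
$$\|H^{1/2}AH^{1/2}\|_F=1,\qquad|\operatorname{tr}\{A(T_*-T')\}|=D(T_*,T').$$
By (N2), $S\preceq2T_*\preceq2H$. By (N1), $|\operatorname{tr}\{A(S-T_*)\}|\le\|S-T_*\|_H\le2\varepsilon$. By (C2)(a), $\operatorname{Var}\operatorname{tr}(AW_l)\le4\kappa/b$.

It follows from (1) that, with the stated probability, for every $T'$ the median is within $\varepsilon'/2$ of $\operatorname{tr}(AT_*)$. Whenever $D(T_*,T')>\varepsilon'$, the matrix $T_*$ then beats $T'$ and $T'$ does not beat $T_*$. Hence $T_*$ has score at most $\varepsilon'$, and every such $T'$ has a larger score. Thus $D(T_*,\widehat T)\le\varepsilon'\le1/4$.

This inequality implies $T_*+\widehat T\preceq3T_*\preceq6S$. By (N1), $\|\widehat T-T_*\|_S\le6\varepsilon'$, and the claim follows from the triangle inequality. ∎

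**Proof of Theorem 2.** Choose a maximal family of disjoint balls $B(y_i,h)$ with $y_i\in L_h(1/k)$. It has at most $k$ members, and every point of $L_h(1/k)$ is within $2h$ of some $y_i$. The algorithms do not depend on the $y_i$, so we can treat each one separately and take a union bound.

*Under (C1).* Run Table 1 on the block averages multiplied by $\sqrt b/\sigma$, with $r=h\sqrt b/\sigma$. Condition (R) holds by Lemma 5, and $\sigma/\sqrt b\le C\eta$. Proposition 10 with $\mu=y_i\sqrt b/\sigma$ gives part 1 with probability at least $1-k^{-7}$.

Let $\widehat Y$ be the point selected from the list, in the original scale. Part 2 follows from Lemma 9, with $z$ a constant so large that $|\mathcal L|^2(2/z)^{12t}\le1/k$.

*Under (C2).* For $c_0$ small we have $m\ge12t$, and then $\sqrt{\kappa/b}\le C\eta$. Run Table 2. In the log-concave case, a view is a quadratic function of $b$ independent replicates, whose joint law is log-concave. So (R) holds by Lemma 5. In either case of (C2)(c), Proposition 10 is therefore available.

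Fix $y_i$. Let $\mathcal B$ be the event that the shape lies in $B(y_i,h)$. Pick a measure $F_*$ in $\mathcal B$ that satisfies (C2)(b), and put $S^j=S_{\nu_j}(F_*)$. The difference $S_\nu(F)-S_\nu(F_*)$ does not depend on $\nu$. By (N3) and (N1),
$$\|S_{\nu_j}(F)-S^j\|_{S^j}\le4h\quad\text{for all }j\text{ and all }F\in\mathcal B.\tag{6}$$

We claim that each $\mathcal M_j$ contains a matrix $H$ with
$$S^j/2\preceq H\preceq2S^j.\tag{7}$$
For $j=k$ and $H=\operatorname{diag}(1,\nu_kI)$, condition (C2)(b) gives $\|H^{-1/2}S^kH^{-1/2}-I\|\le1/4+1/16$. So (7) holds.

Suppose that (7) holds for some $j\ge1$. For $F\in\mathcal B$, (6), (7) and (N2) give $S_0(F)\preceq2S^j\preceq4H$. By (C2)(a), the whitened views $H^{-1/2}W_lH^{-1/2}$ have covariance at most $(16\kappa/b)I$. By (6), (7) and (N1), their mean is within $8h$ of $H^{-1/2}S^{j-1}H^{-1/2}$ in Frobenius norm.

By Proposition 10, except with probability $k^{-8}$, the output contains a matrix $T$ with $\|T-S^{j-1}\|_H\le C(h+\eta)$. Since $H\preceq2S^j\preceq4S^{j-1}$, (N1) gives
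$$\|T-S^{j-1}\|_{S^{j-1}}\le C(h+\eta).$$
For $c_0$ small, $T$ is positive definite, so it enters the pool.

The pool has at most $C(k\log k)^2$ elements. Consider a fresh unit in $\mathcal B$ and put $S=S_{\nu_{j-1}}(F)$. By (6), (N1) and (N2), $\|T-S\|_S\le C(h+\eta)$. Apply Lemma 11 with $z$ a large constant, and use (6) again. With probability at least $1/2$, this unit selects a matrix $\widehat T$ with
$$\|\widehat T-S^{j-1}\|_{S^{j-1}}\le C(h+\eta).\tag{8}$$
The constant in (8) does not depend on $j$, because the step used only (6) and (7). For $c_0$ small, (8) and (N2) imply (7) for $j-1$. The probability that none of the $\lceil16k\log k\rceil$ units succeeds is at most $k^{-8}$.

There are $k$ steps and at most $k$ points $y_i$, so the total failure probability is at most $2k^{-6}\le1/k$. Put $\mathcal L=\mathcal M_0$. Part 1 follows from (8) with $j=1$, (N2) and the triangle inequality.

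Let $\widehat Y$ be the matrix selected from $\mathcal L$ at variance $\tau^2$. Part 2 follows from part 1, (N3), Lemma 11 with a large constant $z$, and (N2). Table 2 calls Table 1 at most $Ck^2\log k$ times, in dimension at most $(d+1)^2$, so its cost is polynomial. ∎

**Proof of Theorem 3.** Condition on $(\mathcal L,\widehat Y)$ satisfying Theorem 2. The expected total variation distance between $\widehat Q$ and the law of $\widehat Y$ is at most $k^{-2}$. So this distance is at most $1/k$ with probability at least $1-1/k$. For a random unit,
$$\mathbb P\{\operatorname{dist}(\widehat Y,Y)>\rho\}\le Q\{p_h<1/k\}+1/k.$$
Consequently, for all $y$ and $h'$,
$$p_{h'}(y)\le\widehat p_{h'+\rho}(y)+\beta,\qquad\widehat p_{h'}(y)\le p_{h'+\rho}(y)+\beta.\tag{9}$$
The inclusions follow. For the last claim, every point in a covering ball of mass at least $1/k$ has $p_h\ge1/k$. The other covering balls have total mass at most $N/k$. ∎

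**Proof of Theorem 12.** Work on the event of Theorem 3. Here $\beta=2/k\le\lambda/4$, and we may assume that $\rho\ge h$.

If $c\in\mathcal L$ is within $\rho$ of a support point $y$, then (9) gives $\widehat p_{3\rho}(c)\ge\widehat p_{h+\rho}(y)\ge\lambda/2$. So $c$ is a core point. Conversely, a core point has $p_{4\rho}(c)\ge\lambda/4>0$, so it is within $4\rho$ of some $\mathcal S_j$. Let $\mathcal C_j$ be the set of core points within $4\rho$ of $\mathcal S_j$. Distinct sets $\mathcal C_j$ are more than $5\rho$ apart, so no edge joins them.

By Theorem 2, the closed balls of radius $\rho$ around the list points within $\rho$ of $\mathcal S_j$ cover $\mathcal S_j$. Since $\mathcal S_j$ is connected, these points are linked by edges of length at most $2\rho$. Every other point of $\mathcal C_j$ is within $5\rho$ of one of them. Hence the components of the graph are $\mathcal C_1,\dots,\mathcal C_J$. A unit with $Y\in\mathcal S_j$ has $\widehat Y\in\mathcal C_j$ with probability at least $1-1/k$. ∎

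**Proof of Corollary 13.** The choice of $k$ gives (C2)(b) and (C2)(c). Take $h=0$ and $\lambda=w$. For $C$ large, the condition on $m$ gives $\eta\le c_0$ and $13\rho<\Delta$. Now apply Theorem 12. The Gaussian statement follows from Lemma 1. ∎
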